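\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[bookmarksnumbered]{hyperref}

\title{Bousfield localisations of half-integer height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bc}[1]{\langle #1 \rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}

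\begin{document}

\begin{abstract}
\noindent
We determine which classes of Eilenberg--Mac Lane spaces occur as the acyclic ones for a homology theory, completing a classification begun by Bousfield in 1982. At each prime such a class is described by a height, which is equal to $n$ for the Morava $K$-theory $K(n)$. We prove that the possible heights are exactly $1, \frac32, 2, \frac52, \dots, \infty$. In particular, for each $n \geqslant 2$ there is a homology theory for which $K(\Z,n+1)$ is acyclic and $K(\Z/p,n)$ is not. Its localisation functor sends every nilpotent Postnikov space of finite type to its $p$-completed $n^\text{th}$ Postnikov section. The examples come from identifying cyclotomic completion with localisation at an Eilenberg--Mac Lane space and then applying the disproof of the telescope conjecture.
\end{abstract}

\maketitle

\section*{Introduction}

A basic test of a Bousfield localisation is its effect on Eilenberg--Mac Lane spaces, since these are the layers of every Postnikov tower. For Morava $K$-theory the answer is due to Ravenel and Wilson \cite{RavWil80}. Bousfield then studied the question for an arbitrary homology theory in \cite{Bou82} and returned to it in \cite{Bou97}. He found that there are very few possibilities. At a prime $p$, everything is decided by the point at which the spaces
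\[
K(\Z,1), \quad K(\Z/p,1), \quad K(\Z,2), \quad K(\Z/p,2), \quad K(\Z,3), \quad K(\Z/p,3), \quad \dots
\]
become acyclic. We number these spaces $0, \frac12, 1, \frac32, 2, \frac52, \dots$ and call the number of the last non-acyclic one the \emph{height} of the theory. The Morava $K$-theory $K(n)$ has height $n$.

To turn this into a classification one has to know which heights occur. The problem lies with the half-integers: can $K(\Z,n+1)$ be acyclic while $K(\Z/p,n)$ is not? If it cannot, then every homology theory has the same acyclic Eilenberg--Mac Lane spaces as a wedge of Morava $K$-theories and ordinary theories. This question goes back to Bousfield's work, and we know of no earlier answer. Familiar theories offer no help, since no ring spectrum has half-integer height.

In this paper we solve the problem. For every prime $p$, the heights of the theories which are non-trivial mod $p$ are exactly
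\[
1, \quad \tfrac32, \quad 2, \quad \tfrac52, \quad 3, \quad \dots, \quad \infty.
\]
Thus there is one further acyclicity pattern between any two consecutive Morava $K$-theories of positive height. The list is unchanged if we allow all stable left or right localisations of spectra in the sense of Barnes and Roitzheim \cite{BarRoi12}.

The new theories have a simple effect on spaces. For $n \geqslant 2$ we find a homology theory whose localisation of any nilpotent Postnikov space of finite type is the $p$-completed $n^\text{th}$ Postnikov section. A map of such spaces is therefore a homology isomorphism precisely when it is an isomorphism on the first $n$ of the $p$-completed homotopy groups. No Morava $K$-theory has this property, and for $n=1$ no homology theory has it.

The source of these theories is the failure of the telescope conjecture. Barnes and Roitzheim proposed in \cite[Section 9]{BarRoi12} to study that conjecture through right localisations, that is, through acyclic objects. Burklund, Hahn, Levy and Schlank \cite{BHLS23} have since disproved it, by showing that the infinite cyclotomic extension of the $T(n)$-local sphere has non-trivial acyclic objects. This extension was constructed by Carmeli, Schlank and Yanovski \cite{CSY24} as a summand of the $T(n)$-local suspension spectrum of $K(\Z,n+1)$, following Westerland's $K(n)$-local work \cite{Wes17}. Our key observation is that this summand has the same acyclic objects as the whole reduced suspension spectrum. The proof of this observation is short. The deep input is the theorem of \cite{BHLS23}, which we quote. Some such input is unavoidable for theories with a finite acyclic, as we show that any half-integer example of that kind contradicts the telescope conjecture.

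\bigskip

We begin in Section \ref{sec:height} by defining the height of a stable localisation and reproving Bousfield's description of the acyclic Eilenberg--Mac Lane spaces. Section \ref{sec:techniques} states the results on telescopic localisation that we use.

Section \ref{sec:half} constructs the theories of half-integer height and computes the height of every theory with a finite acyclic. In Section \ref{sec:classification} we rule out heights below $1$ and obtain the classification, Theorem \ref{thm:main}.

The last two sections examine the new localisations. Section \ref{sec:postnikov} identifies the left localisation of a Postnikov space, and Section \ref{sec:right} describes the largest example at each telescopic height in terms of a right localisation.

\section{The height of a stable localisation}\label{sec:height}

For homology theories the material of this section is due to Bousfield \cite{Bou82}, apart from the numbering by half-integers. We give the proofs, as we need them for all stable localisations.

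Throughout, $\A$ is a \textbf{localising subcategory} of the stable homotopy category, meaning a full triangulated subcategory closed under coproducts. Such a subcategory is closed under retracts, homotopy colimits and smashing with any spectrum. The acyclic objects of a stable left localisation and the colocal objects of a stable right localisation are examples, see \cite{BarRoi12}. The main example is
\[
\A_E = \{ Y \mid E \wedge Y \simeq * \}
\]
for a spectrum $E$. As usual, $\bc{E} \leqslant \bc{E'}$ means that $\A_{E'} \subseteq \A_E$.

A pointed space is \textbf{$\A$-acyclic} if its reduced suspension spectrum lies in $\A$. A map of spaces $f$ is an \textbf{$\A$-equivalence} if the cofibre of $\Sigma^\infty_+ f$ lies in $\A$. We omit $\Sigma^\infty$ when smashing a spectrum with a pointed space.

\begin{lemma}\label{lem:fibre}
Let $F \to X \to Y$ be a fibre sequence with $Y$ connected. If $F$ is $\A$-acyclic, then $X \to Y$ is an $\A$-equivalence.
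\end{lemma}

\begin{proof}
The map $\Sigma^\infty_+ X \to \Sigma^\infty_+ Y$ is the homotopy colimit over $y \in Y$ of the maps $\Sigma^\infty_+ F_y \to \Sph$. The cofibres of these lie in $\A$.
\end{proof}

\begin{lemma}\label{lem:groups}
Let $j \geqslant 1$. The class of abelian groups $G$ for which $K(G,j)$ is $\A$-acyclic is closed under retracts, extensions, direct sums and filtered colimits. If it contains $G$, then it contains $G/p$ for every prime $p$. If it contains $\Z$, then it contains all abelian groups.
\end{lemma}

\begin{proof}
Retracts and filtered colimits are clear. Extensions follow from Lemma \ref{lem:fibre}, and a direct sum is a filtered colimit of finite ones. The cone of $p \colon G \to G$ is quasi-isomorphic to its homology, so there is a fibre sequence
\[
K(G,j) \xrightarrow{\ p \ } K(G,j) \longrightarrow K(G/p,j) \times K(G[p],j+1).
\]
If $K(G,j)$ is acyclic, then so is the base, and so is its retract $K(G/p,j)$. For the last statement, write a group as a quotient of free abelian groups and apply Lemma \ref{lem:fibre} again.
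\end{proof}

Fix a prime $p$ and write $Y/p = Y \wedge \Sph/p$. We say that a space or a spectrum is \textbf{acyclic mod $p$} if it is acyclic for the localising subcategory $\{Y \mid Y/p \in \A\}$. For spaces this property is invariant under mod $p$ homology isomorphisms. One of these is the Bockstein map
\[
K(\Z/p^\infty,j) \longrightarrow K(\Z,j+1), \qquad j \geqslant 1,
\]
whose fibre is $K(\Z[1/p],j)$. We define spaces $B_h$ for $h = 0, \frac12, 1, \frac32, \dots$ by
\[
B_{n} = K(\Z,n+1) \qquad \text{and} \qquad B_{n-\frac12} = K(\Z/p,n).
\]
By Lemma \ref{lem:groups} and the Bockstein map, if $B_h$ is acyclic mod $p$, then so is $B_{h+\frac12}$.

\begin{definition}
Suppose that $\Sph/p \notin \A$, so that $B_0 = S^1$ is not acyclic mod $p$. The \textbf{height} $\height_p(\A)$ is the largest $h$ for which $B_h$ is not acyclic mod $p$, or $\infty$ if there is no largest one. If $\Sph/p \in \A$, we put $\height_p(\A) = -\infty$. For a spectrum $E$ we write $\height_p(E) = \height_p(\A_E)$.
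\end{definition}

By a \textbf{half-integer} we always mean a number of the form $n - \frac12$ with $n \in \Z$.

\begin{ex}\label{ex:morava}
The spectrum $K(\infty) = H\Z/p$ has height $\infty$. For $1 \leqslant n < \infty$ the Morava $K$-theory $K(n)$ has height $n$ by \cite{RavWil80}. For $p=2$ see the appendix of \cite{JohWil85}.
\end{ex}

\begin{proposition}[Bousfield]\label{prop:pattern}
Let $h = \height_p(\A)$, let $G$ be an abelian group and let $j \geqslant 1$. Then $K(G,j)$ is acyclic mod $p$ if and only if one of the following holds.
\begin{itemize}
\item $j \leqslant h$ and $G$ is uniquely $p$-divisible.
\item $j = h+\frac12$ and $G$ is $p$-divisible.
\item $j = h+1$ and $G$ is $p$-divisible modulo its torsion subgroup.
\item $j \geqslant h + \frac32$.
\end{itemize}
\end{proposition}

\begin{proof}
If $G$ is uniquely $p$-divisible, then $K(G,j)$ has no reduced mod $p$ homology and so is acyclic mod $p$.

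Suppose that $j \leqslant h + \frac12$. Then $K(\Z/p,j)$ is not acyclic mod $p$, so by Lemma \ref{lem:groups} the space $K(G,j)$ can only be acyclic mod $p$ if $G/p=0$. Such a group is the sum of a uniquely $p$-divisible group and copies of $\Z/p^\infty$. As $K(\Z/p^\infty,j)$ is acyclic mod $p$ exactly when $j > h$, this gives the first two cases.

Suppose that $j = h+1$. Then $K(\Z/p,j)$ is acyclic mod $p$, and hence so is $K(G,j)$ for every torsion group $G$. By Lemma \ref{lem:fibre} we may therefore assume that $G$ is torsion-free. Lifting a basis of $G/p$ gives a free subgroup $G' \subseteq G$ with $G/G'$ uniquely $p$-divisible. The map $K(G',j) \to K(G,j)$ is a mod $p$ homology isomorphism. Since $K(\Z,j) = B_h$ is not acyclic mod $p$, we see that $K(G,j)$ is acyclic mod $p$ exactly when $G'=0$.

In the remaining case $K(\Z,j)$ is acyclic mod $p$, and Lemma \ref{lem:groups} applies.
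\end{proof}

\begin{rmk}\label{rmk:integral}
A spectrum $Y$ lies in $\A$ if and only if $Y \wedge H\Q$ and all the $Y/p$ do, because the fibre of $Y \to Y \wedge H\Q$ is built from the $Y/p$. Hence knowing which spaces $K(G,j)$ are $\A$-acyclic is equivalent to knowing $\height_p(\A)$ for all $p$ and knowing whether $H\Q \in \A$.
\end{rmk}

\section{Some telescopic techniques}\label{sec:techniques}

We now collect the results from chromatic homotopy theory that enter our proofs. For $n \geqslant 1$ let $F(n)$ be a finite $p$-local spectrum of type $n$ and let $T(n)$ be the telescope of a $v_n$-self map of $F(n)$. Their Bousfield classes do not depend on the choices \cite{HopSmi98}. For each $m \geqslant 0$ there is a decomposition
\begin{equation}\label{eq:decomposition}
\bc{\Sph} = \bc{\Sph[1/p]} \vee \bc{T(1)} \vee \dots \vee \bc{T(m)} \vee \bc{F(m+1)}
\end{equation}
in which any two distinct terms have trivial smash product, see \cite[Section 5]{HovPal99}. It follows that
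\begin{equation}\label{eq:below}
\bc{E} = \bc{E \wedge T(n)} = \bc{E/p} \qquad \text{whenever } \bc{E} \leqslant \bc{T(n)}.
\end{equation}

Fix $n \geqslant 1$. We write $\one = L_{T(n)} \Sph$ and $\one[X] = L_{T(n)} \Sigma^\infty_+ X$. If $X$ is an infinite loop space, then $\one[X]$ is a commutative ring spectrum. Let $C_{p^r}$ be the subgroup of order $p^r$ in $\Z/p^\infty$. The first part of the next result is \cite[Theorem E]{CSY22}. The other two are proved in \cite{CSY24} and summarised in its Section 1.1.

\begin{theorem}[Carmeli--Schlank--Yanovski]\label{thm:csy}
The following statements hold for $n \geqslant 1$.
\begin{enumerate}
\item The space $K(\Z/p,n+1)$ is $T(n)$-acyclic.
\item There is an idempotent $\varepsilon \in \pi_0 \one[K(C_p,n)]$ such that, for every $r \geqslant 1$, the map
\[
\one[K(C_{p^r},n)] \longrightarrow \one[K(C_{p^r}/C_p,n)]
\]
is the projection onto the factor on which the image of $\varepsilon$ is invertible.
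\item The complementary factor $R_r = \one[K(C_{p^r},n)][(1-\varepsilon)^{-1}]$ is a $T(n)$-local Galois extension of $\one$ with group $(\Z/p^r)^\times$.
\end{enumerate}
\end{theorem}

\begin{definition}
The \textbf{infinite cyclotomic extension} $R_\infty$ is the $T(n)$-local homotopy colimit of the $R_r$ along the maps induced by the inclusions $C_{p^r} \subset C_{p^{r+1}}$. Left localisation at $T(n) \wedge R_\infty$ is called \textbf{cyclotomic completion} and is denoted by $L_{\mathrm{cyc}}$.
\end{definition}

We use the disproof of the telescope conjecture in the following form, see \cite[Theorem A and Section 1.1]{BHLS23}.

\begin{theorem}[Burklund--Hahn--Levy--Schlank]\label{thm:bhls}
For every prime $p$ and every $n \geqslant 2$ there is a $T(n)$-local spectrum $Y$ for which $Y \to L_{\mathrm{cyc}} Y$ is not an equivalence.
\end{theorem}

In Sections \ref{sec:postnikov} and \ref{sec:right} we will also need two results of \cite{BCSY24}. The first extends a $K(n)$-local theorem of Hopkins and Lurie. We call a space an \textbf{$n$-finite $p$-space} if it is connected, its homotopy groups are finite $p$-groups and they vanish above degree $n$.

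\begin{theorem}[Barthel--Carmeli--Schlank--Yanovski]\label{thm:bcsy}
The following statements hold for $n \geqslant 1$.
\begin{enumerate}
\item Let $B$ be an $n$-finite $p$-space. Taking the homotopy limit gives an equivalence from local systems of $T(n)$-local spectra on $B$ to $T(n)$-local modules over $\one^{B}$. In particular, a local system with trivial homotopy limit is trivial.
\item Cyclotomic completion is smashing on $T(n)$-local spectra, that is,
\[
L_{\mathrm{cyc}} Y \simeq L_{T(n)}(Y \wedge L_{\mathrm{cyc}} \one).
\]
\end{enumerate}
\end{theorem}

\section{Localisations of half-integer height}\label{sec:half}

Our aim in this section is to compute the Bousfield classes of $K(\Z/p,n)$ and $K(\Z,n+1)$ after smashing with $T(n)$. The half-integer heights come from the difference between the two.

\begin{lemma}\label{lem:finitelevel}
For $n \geqslant 1$ the spectrum $T(n)$ is a retract of $T(n) \wedge K(\Z/p,n)$.
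\end{lemma}

\begin{proof}
By Theorem \ref{thm:csy} with $r=1$, the fibre of $\one[K(C_p,n)] \to \one$ is $R_1$. Hence $T(n) \wedge K(\Z/p,n) \simeq T(n) \wedge R_1$. The unit $\one$ is the homotopy fixed point spectrum of $R_1$ for a group of order $p-1$. This order is invertible, so $\one$ is a retract of $R_1$.
\end{proof}

The next result is the key to the paper.

\begin{proposition}\label{prop:key}
For $n \geqslant 1$ we have
\[
\bc{T(n) \wedge K(\Z,n+1)} = \bc{T(n) \wedge R_\infty}.
\]
Thus cyclotomic completion is left localisation at $T(n) \wedge K(\Z,n+1)$.
\end{proposition}

\begin{proof}
Let $K = K(\Z/p^\infty,n)$. The Bockstein map $K \to K(\Z,n+1)$ is a $T(n)$-equivalence, so we may work with $K$.

By Theorem \ref{thm:csy}, the fibre of
\[
\one[K(C_{p^r},n)] \longrightarrow \one[K(C_{p^r}/C_p,n)]
\]
maps by an equivalence to the factor $R_r$. These equivalences are compatible with the inclusions $C_{p^r} \subset C_{p^{r+1}}$, since all the splittings come from the one idempotent $\varepsilon$. We pass to the homotopy colimit over $r$. The quotient map $\Z/p^\infty \to (\Z/p^\infty)/C_p$ is identified with multiplication by $p$ on $\Z/p^\infty$. Writing $\mu \colon K \to K$ for the map of spaces that this induces, we obtain an exact triangle
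\[
T(n) \wedge R_\infty \longrightarrow T(n) \wedge K \xrightarrow{\ 1 \wedge \mu \ } T(n) \wedge K \longrightarrow \Sigma T(n) \wedge R_\infty.
\]
Here we have removed the summand coming from the basepoint, on which $\mu$ is the identity.

Let $Y$ be a spectrum. If $Y \wedge T(n) \wedge K$ is trivial, then the triangle shows that $Y \wedge T(n) \wedge R_\infty$ is trivial.

Conversely, suppose that $Y \wedge T(n) \wedge R_\infty$ is trivial. Then $\mu$ induces a self-equivalence of $Y \wedge T(n) \wedge K$. Therefore
\[
Y \wedge T(n) \wedge K \simeq Y \wedge T(n) \wedge \hocolim \bigl( K \xrightarrow{\mu} K \xrightarrow{\mu} \cdots \bigr).
\]
The homotopy colimit is the Eilenberg--Mac Lane space of the group $(\Z/p^\infty)[1/p] = 0$, so it is contractible.
\end{proof}

\begin{definition}\label{def:H}
Let $C(n)$ be the fibre of $\one \to L_{\mathrm{cyc}} \one$. We define
\[
H(n) = T(n) \wedge C(n).
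\]
\end{definition}

\begin{theorem}\label{thm:existence}
Let $p$ be a prime and $n \geqslant 2$. Then
\[
H(n) \wedge K(\Z,n+1) \simeq * \qquad \text{and} \qquad H(n) \wedge K(\Z/p,n) \not\simeq *.
\]
Hence $H(n)$ has height $n-\frac12$.
\end{theorem}

\begin{proof}
By construction $C(n) \wedge T(n) \wedge R_\infty$ is trivial, so Proposition \ref{prop:key} gives the first statement.

Suppose that $H(n)$ were trivial. Then $\one \to L_{\mathrm{cyc}} \one$ would be a $T(n)$-equivalence, and by Theorem \ref{thm:bcsy} every $T(n)$-local spectrum would be cyclotomically complete. This contradicts Theorem \ref{thm:bhls}. So $H(n)$ is non-trivial, and it is a retract of $H(n) \wedge K(\Z/p,n)$ by Lemma \ref{lem:finitelevel}. Finally, $\bc{H(n)} = \bc{H(n)/p}$ by \eqref{eq:below}, which gives the height.
\end{proof}

\begin{ex}
For the theory $H(2)$ at any prime $p$, the space $K(\Z,3)$ is acyclic and $K(\Z/p,2)$ is not. By Lemma \ref{lem:fibre}, the map $B\mathrm{String} \to B\mathrm{Spin}$ is an $H(2)$-equivalence.
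\end{ex}

The same two computations give the height of a large class of theories. We say that $E$ \textbf{has a finite acyclic} at $p$ if $E \wedge F(m+1) \simeq *$ for some $m$.

\begin{theorem}\label{thm:bounded}
Let $E$ have a finite acyclic at $p$ and suppose that $E/p \not\simeq *$. Then there is a largest $n \geqslant 1$ with $E \wedge T(n) \not\simeq *$, and
\[
\height_p(E) =
\begin{cases}
n & \text{if } E \wedge T(n) \wedge R_\infty \not\simeq *, \\
n - \frac12 & \text{if } E \wedge T(n) \wedge R_\infty \simeq *,
\end{cases}
\]
where $R_\infty$ is formed at this $n$. In the second case $E \wedge K(n) \simeq *$, so that $\bc{T(n)} \neq \bc{K(n)}$.
\end{theorem}

\begin{proof}
By \eqref{eq:decomposition} and \eqref{eq:below}, the class $\bc{E/p}$ is a finite wedge of classes $\bc{E \wedge T(i)}$ with $i \geqslant 1$. So $n$ exists and
\[
\bc{E/p} = \bc{E \wedge T(1)} \vee \dots \vee \bc{E \wedge T(n)}.
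\]
Theorem \ref{thm:csy} gives $\height_p(T(i)) \leqslant i$. Hence $\height_p(E) \leqslant n$, and $K(\Z,n+1)$ is $T(i)$-acyclic for $1 \leqslant i < n$. Lemma \ref{lem:finitelevel} gives $\height_p(E) \geqslant n - \frac12$. The height is therefore $n-\frac12$ exactly when $E \wedge T(n) \wedge K(\Z,n+1)$ is trivial, and the formula follows from Proposition \ref{prop:key}.

In the second case $E/p \wedge K(n) \wedge K(\Z,n+1)$ is trivial. The K\"unneth theorem for $K(n)$ and Example \ref{ex:morava} then give $E \wedge K(n) \simeq *$.
\end{proof}

So the telescope conjecture would have excluded half-integer heights for theories with a finite acyclic. The nilpotence theorem excludes them for ring spectra. The following argument is of a standard kind, compare \cite[Theorem E]{CSY22}.

\begin{corollary}\label{cor:ring}
No ring spectrum has half-integer height.
\end{corollary}

\begin{proof}
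Suppose that the ring spectrum $E$ has height $n-\frac12$ with $n \geqslant 1$. For $n \leqslant m \leqslant \infty$ the space $K(\Z,n+1)$ is not $K(m)$-acyclic, so the K\"unneth theorem gives $E \wedge K(m) \simeq *$. The $p$-local ring spectrum $E \wedge F(n) \wedge DF(n)$ is thus $K(m)$-acyclic for all $0 \leqslant m \leqslant \infty$. It is trivial by the nilpotence theorem \cite[Theorem 3]{HopSmi98}, and so is its module $E \wedge F(n)$. Hence $E$ has a finite acyclic and $E \wedge T(m) \simeq *$ for $m \geqslant n$. This contradicts Theorem \ref{thm:bounded}.
\end{proof}

\section{The classification of acyclicity patterns}\label{sec:classification}

It remains to decide the heights $0$ and $\frac12$. They do not occur for any localising subcategory. This rests on classical splitting theorems, and we do not claim it as new.

\begin{proposition}\label{prop:low}
If $\mathbb{C}P^\infty = K(\Z,2)$ is acyclic mod $p$ for $\A$, then $\Sph/p \in \A$.
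\end{proposition}

\begin{proof}
In this proof ``acyclic'' means acyclic mod $p$. By Snaith's theorem \cite{Sna74}, the suspension spectrum of $Q\mathbb{C}P^\infty = \Omega^\infty \Sigma^\infty \mathbb{C}P^\infty$ is the wedge of the positive extended powers of $\Sigma^\infty \mathbb{C}P^\infty$. Hence $Q\mathbb{C}P^\infty$ is acyclic. The space $BU$ is a retract of it by \cite{Seg73}, and each $BU(r)$ is a stable retract of $BU$ by \cite{Sna79}. So $BU$ and the $BU(r)$ are acyclic. As $\Omega SU \simeq BU$, Lemma \ref{lem:fibre} applied to the path fibration shows that $SU$ is acyclic.

Now take $r = p+1$. The map $BSU(r) \times BU(1) \to BU(r)$ given by the centre of $U(r)$ has fibre $B\Z/r$, which is acyclic. Hence $BSU(r)$ is acyclic. From the fibre sequence
\[
SU \longrightarrow SU/SU(r) \longrightarrow BSU(r)
\]
we conclude that $SU/SU(r) = U/U(r)$ is acyclic.

Let $P = \Sigma (\mathbb{C}P^\infty / \mathbb{C}P^{r-1})$, which is a subcomplex of $U/U(r)$. For $N > r$, the subcomplex $\Sigma(\mathbb{C}P^{N-1}/\mathbb{C}P^{r-1})$ of $P$ is a stable retract of $U(N)/U(r)$ by \cite{Mil85}. So the stable homotopy classes
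\[
\bigl( U(N)/U(r) \bigr) \wedge \Sph/p \longrightarrow P \wedge \Sph/p
\]
that extend the inclusion of this subcomplex form a non-empty set, and this set is finite. The inverse limit of these sets over $N$ is non-empty. An element of it gives a map $(U/U(r)) \wedge \Sph/p \to P \wedge \Sph/p$ whose restriction to $P \wedge \Sph/p$ is a homology isomorphism. Thus $P \wedge \Sph/p$ is a retract of $(U/U(r)) \wedge \Sph/p$, and $P$ is acyclic.

Since $P$ and $\mathbb{C}P^\infty$ are acyclic, so is $\mathbb{C}P^{r-1}$. Hence $\A$ contains $\mathbb{C}P^{r-1} \wedge \Sph/p$, which is a finite spectrum of type $1$. The thick subcategory theorem \cite[Theorem 7]{HopSmi98} now gives $\Sph/p \in \A$.
\end{proof}

We can now put the pieces together.

\begin{theorem}\label{thm:main}
For every localising subcategory $\A$ and every prime $p$ we have
\[
\height_p(\A) \in \bigl\{ -\infty, \ 1, \ \tfrac32, \ 2, \ \tfrac52, \ 3, \ \dots, \ \infty \bigr\}.
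\]
Conversely, choose an element $h_p$ of this set for every prime $p$. Then there is a spectrum $E$ with $\height_p(E) = h_p$ for all $p$, and it may be chosen to be rationally trivial or to be rationally non-trivial. These choices correspond bijectively, through Proposition \ref{prop:pattern}, to the classes of Eilenberg--Mac Lane spaces of abelian groups that occur as the acyclic ones for a homology theory.
\end{theorem}

\begin{proof}
Proposition \ref{prop:low} excludes the heights $0$ and $\frac12$. For the converse, define a $p$-local spectrum
\[
E_p =
\begin{cases}
* & \text{if } h_p = -\infty, \\
K(n) & \text{if } h_p = n \text{ with } n \in \{1, 2, \dots, \infty\}, \\
H(n) & \text{if } h_p = n - \frac12 \text{ with } n \geqslant 2.
\end{cases}
\]
It has height $h_p$ by Example \ref{ex:morava} and Theorem \ref{thm:existence}. It is rationally trivial, and $E_p/q \simeq *$ for primes $q \neq p$. So we may take $E = \bigvee_p E_p$ or $E = H\Q \vee \bigvee_p E_p$. The last statement follows from Remark \ref{rmk:integral}.
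\end{proof}

\begin{corollary}
Every stable left localisation of spectra has the same acyclic spaces $K(G,j)$, for $G$ abelian and $j \geqslant 1$, as some homological localisation. \qed
\end{corollary}

We may also regard the theorem as a computation in the Bousfield lattice.

\begin{corollary}
The Bousfield classes of the reduced suspension spectra of the spaces $B_h$ satisfy
\begin{align*}
\bc{\Sph/p} &= \bc{K(\Z/p,1)} = \bc{K(\Z,2) \wedge \Sph/p} \\
&> \bc{K(\Z/p,2)} > \bc{K(\Z,3) \wedge \Sph/p} \\
&> \bc{K(\Z/p,3)} > \bc{K(\Z,4) \wedge \Sph/p} > \cdots
\end{align*}
with every inequality strict. \qed
\end{corollary}

\section{Postnikov sections as left localisations}\label{sec:postnikov}

We now turn to the localisation of spaces with respect to $H(n)$, as constructed in \cite{Bou75}. The localisations of nilpotent Postnikov spaces were studied in general in \cite{Bou82}. For our theories there is a direct argument using Theorem \ref{thm:bcsy}. In the next two results $n \geqslant 1$, and $E$ is any non-trivial spectrum with $\bc{E} \leqslant \bc{T(n)}$.

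\begin{lemma}\label{lem:fibrewise}
Let $B$ be an $n$-finite $p$-space and let $f \colon X \to Y$ be an $E$-equivalence of spaces over $B$. Then the map of homotopy fibres $f_b \colon X_b \to Y_b$ is an $E$-equivalence for every $b \in B$.
\end{lemma}

\begin{proof}
Let $W_b$ be the cofibre of $\Sigma^\infty_+ f_b$. The homotopy colimit of the $W_b$ over $B$ is the cofibre of $\Sigma^\infty_+ f$, which is $E$-acyclic. Let $Z$ be an $E$-local spectrum. Then $Z$ is $T(n)$-local, so the function spectra $F(W_b,Z)$ form a local system of $T(n)$-local spectra with trivial homotopy limit. By Theorem \ref{thm:bcsy} they are all trivial. As this holds for every $Z$, each $W_b$ is $E$-acyclic.
\end{proof}

\begin{proposition}\label{prop:local}
Every $n$-finite $p$-space is $E$-local.
\end{proposition}

\begin{proof}
We start with $K = K(\Z/p,j)$ for $1 \leqslant j \leqslant n$. This is not $E$-acyclic, since $\height_p(E) \geqslant n - \frac12$ by Lemma \ref{lem:finitelevel} and \eqref{eq:below}. Any localisation of $K$ is a product of Eilenberg--Mac Lane spaces of $\Z/p$-vector spaces, see \cite[Section 4.B]{Far96}. As $L_E K$ is connected and not contractible, it has a retract $K(\Z/p,i)$ with $i \geqslant 1$, and this retract is $E$-local. The retraction is essential, so its restriction to $K$ is essential, which forces $i \geqslant j$. Hence $K = \Omega^{i-j} K(\Z/p,i)$ is $E$-local.

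For a general $n$-finite $p$-space $P$ we use induction on the product of the orders of the homotopy groups. The space $P$ is nilpotent. So if it is not contractible, there is a fibration $P \to B$ onto a smaller $n$-finite $p$-space whose fibres are of the form $K(\Z/p,j)$ with $1 \leqslant j \leqslant n$.

Let $f \colon X \to Y$ be an $E$-equivalence. The map $\Map(Y,B) \to \Map(X,B)$ is a weak equivalence by induction. It therefore suffices to compare, for each map $Y \to B$, the spaces of lifts of $Y$ and of $X$ to $P$. This comparison is the map
\[
\holim_{b \in B} \Map(Y_b,P_b) \longrightarrow \holim_{b \in B} \Map(X_b,P_b).
\]
It is a weak equivalence, because $P_b$ is $E$-local and $f_b$ is an $E$-equivalence by Lemma \ref{lem:fibrewise}.
\end{proof}

By a \textbf{Postnikov space of finite type} we mean a connected space whose homotopy groups are finitely generated and almost all zero. We write $P_n$ for the $n^\text{th}$ Postnikov section and $X^\wedge_p$ for the $p$-completion of \cite{BouKan72}.

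\begin{theorem}\label{thm:postnikov}
Let $n \geqslant 2$. For every nilpotent Postnikov space $X$ of finite type, the natural map
\[
X \longrightarrow P_n(X^\wedge_p)
\]
is an $H(n)$-localisation. For $n=1$ there is no homology theory with the corresponding property.
\end{theorem}

\begin{proof}
The map $X \to X^\wedge_p$ is a mod $p$ homology isomorphism, and hence an $H(n)$-equivalence. The homotopy groups of $X^\wedge_p$ are the $p$-completions of those of $X$. So the fibre of $X^\wedge_p \to P_n(X^\wedge_p)$ is built by finitely many fibrations from spaces $K(G,j)$ with $j \geqslant n+1$. These are $H(n)$-acyclic by Theorem \ref{thm:existence} and Proposition \ref{prop:pattern}. By Lemma \ref{lem:fibre}, the map in the statement is an $H(n)$-equivalence.

The mod $p$ homology of $X$ is finite in each degree. Hence the Bousfield--Kan tower $\{X_s\}$, whose homotopy limit is $X^\wedge_p$, consists of connected spaces whose homotopy groups are finite $p$-groups. Towers of finite groups have trivial $\lim^1$, so
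\[
P_n(X^\wedge_p) \simeq \holim_s P_n X_s.
\]
Each $P_n X_s$ is $H(n)$-local by Proposition \ref{prop:local}, and therefore so is the homotopy limit.

Finally, suppose that $E$ had this property for $n=1$. Then $K(\Z,2)$ would be $E$-acyclic and $K(\Z/p,1)$ would not. By Proposition \ref{prop:low} the first condition gives $E/p \simeq *$. This contradicts the second, as $\Sigma^\infty K(\Z/p,1)$ is built from $\Sph/p$.
\end{proof}

\begin{corollary}
Let $n \geqslant 2$. A map of nilpotent Postnikov spaces of finite type is an $H(n)$-equivalence if and only if it induces isomorphisms on the $p$-completions of $\pi_1, \dots, \pi_n$. \qed
\end{corollary}

\section{The corresponding right localisation}\label{sec:right}

In \cite[Section 9]{BarRoi12}, a stable left localisation is matched with the right localisation whose colocal objects are its acyclic objects. We end by describing this right localisation for $K(\Z,n+1)$ at telescopic height $n$. Write $\Loc(Y)$ for the localising subcategory generated by a spectrum $Y$. Its objects are the colocal objects for the stable set $\{\Sigma^k Y \mid k \in \Z\}$.

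\begin{proposition}
Let $n \geqslant 2$. Then
\[
\Loc(H(n)) = \{ Y \in \Loc(T(n)) \mid Y \wedge K(\Z,n+1) \simeq * \}.
\]
Moreover, a non-trivial spectrum $E$ with $\bc{E} \leqslant \bc{T(n)}$ has height $n - \frac12$ if $\bc{E} \leqslant \bc{H(n)}$, and has height $n$ otherwise.
\end{proposition}

\begin{proof}
Suppose that $\bc{Y} \leqslant \bc{T(n)}$ and $Y \wedge K(\Z,n+1) \simeq *$. By Proposition \ref{prop:key} the cyclotomic completion of $Y$ is trivial, so Theorem \ref{thm:bcsy} gives $T(n) \wedge Y \wedge L_{\mathrm{cyc}} \one \simeq *$. By \eqref{eq:below} it follows that $Y \wedge L_{\mathrm{cyc}} \one \simeq *$. The fibre of $\Sph \to \one$ is $T(n)$-acyclic and hence $Y$-acyclic. Together these facts give
\[
Y \wedge C(n) \simeq Y \wedge \one \simeq Y.
\]
If $Y \in \Loc(T(n))$, then $\bc{Y} \leqslant \bc{T(n)}$ and the left hand side lies in $\Loc(H(n))$. This proves one inclusion in the first statement. The other follows from Theorem \ref{thm:existence}.

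For the second statement, $E$ has a finite acyclic, and $\height_p(E)$ is $n$ or $n-\frac12$ by Theorem \ref{thm:bounded}. If it is $n - \frac12$, then the equivalence above gives $\bc{E} = \bc{E \wedge C(n)} \leqslant \bc{H(n)}$. Conversely, if $\bc{E} \leqslant \bc{H(n)}$, then $K(\Z,n+1)$ is $E$-acyclic by Theorem \ref{thm:existence}.
\end{proof}

Thus every non-trivial colocal object of this right localisation is a homology theory of height $n-\frac12$. By Theorem \ref{thm:bounded}, each of them is $K(n)$-acyclic and not $T(n)$-acyclic. We have not classified all the Bousfield classes between $\bc{K(n)}$ and $\bc{T(n)}$. What we have identified is exactly the part of the failure of the telescope conjecture that produces new acyclicity patterns of Eilenberg--Mac Lane spaces.

\end{document}
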